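\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\allowdisplaybreaks
\begin{document}

\title{Edgeworth expansions on smooth convex bodies without Cram\'er's condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the remainder in the one-term Edgeworth expansion for a sum of $n$ independent random vectors in $\R^d$, assuming only finite fourth moments. On smooth convex bodies of positive curvature, Matthes obtained the rate $n^{-d/(d+1)}$ in 1975. We prove that the optimal exponent is $(d-\alpha_d)/2$, where $\alpha_d$ is the exponent of the classical lattice point problem for such bodies. The same exponent is optimal for the normal approximation of smooth, positively curved norms of the sum. Known bounds on $\alpha_d$ then improve Matthes' exponent in every dimension $d\geq2$, and we give an application to likelihood ratio statistics. The proof rests on two results of independent interest. The first bounds the Edgeworth remainder on an arbitrary set by lattice point discrepancies. The second shows that a lattice point bound valid for each smooth, positively curved body is automatically uniform in the body, in translations and in smooth weights.
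\end{abstract}

\noindent{\bf AMS 2020 Subject Classification:} Primary 60F05; 11P21; 62E17

\section{Introduction}

\subsection{Edgeworth expansions and discussion of main results}

Let $\xi_1,\ldots,\xi_n$ be independent centred random vectors in $\R^d$, $d\geq2$, whose sum $W$ has identity covariance matrix, and put $L=\sum_{i=1}^n\E|\xi_i|^4$. For a normalised sum of i.i.d.\ vectors with finite fourth moment, $L$ is of order $n^{-1}$. Let $Z$ be standard normal in $\R^d$, with law $\Phi$ and density $p$. The one-term Edgeworth approximation to the law of $W$ is the signed measure
\begin{equation}\label{edge}
\Psi(A)=\int_A\Big(1+\frac16\sum_{i=1}^n\E\big[(\xi_i\cdot x)^3-3|\xi_i|^2\,\xi_i\cdot x\big]\Big)p(x)\,dx .
\end{equation}
The correction term is odd, so $\Psi(A)=\Phi(A)$ when $A=-A$. In the i.i.d.\ case, Cram\'er's condition gives $\PP(W\in A)-\Psi(A)=O(n^{-1})$ uniformly over convex sets \cite{br}, and for sufficiently smooth test functions the condition can be dropped \cite{gh}. For sets it cannot simply be dropped, since a lattice distribution produces an error of order $n^{-1/2}$ on half-spaces. One may then ask how much is gained when the boundary of $A$ is curved.

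Esseen \cite{esseen} obtained the rate $n^{-d/(d+1)}$ for centred balls and pointed out the connection with lattice points. Matthes \cite{matthes} proved the same rate for convex bodies with sufficiently smooth boundary and positive curvature, and showed that it improves to $o(n^{-d/(d+1)})$ for non-lattice summands. For quadratic forms, the optimal rate $n^{-1}$ was reached by Bentkus and G\"otze \cite{bg} for $d\geq9$ and by G\"otze and Zaitsev \cite{gz} for $d\geq5$. The latter authors note that a sharp rate in the plane would solve the circle problem. When the summands lie on a fixed lattice, one can insert number-theoretic estimates directly; see \cite{yarnold} and, for multinomial statistics, \cite{azu,uz}. For general summands and bodies other than ellipsoids, we know of no published improvement of Matthes' exponent.

In this paper, we identify the optimal exponent. Let $\cK_d$ be the class of convex bodies in $\R^d$ that contain the origin in their interior and have $C^\infty$ boundary of everywhere positive Gaussian curvature. Define
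\begin{equation}\label{alpha}
\alpha_d=\inf\big\{\alpha:\ \#(RK\cap\Z^d)-R^d|K|=O_K(R^\alpha)\text{ for every }K\in\cK_d\big\}
\end{equation}
and $\gamma_d=(d-\alpha_d)/2$. We show that the Edgeworth remainder on a body in $\cK_d$ is $O(L^\gamma)$ for every $\gamma<\gamma_d$ (Theorem \ref{main}). We also show that no exponent above $\gamma_d$ is possible, even for symmetric bodies and Rademacher summands (Theorem \ref{opt}). The probabilistic problem is therefore equivalent to the lattice point problem, and no distribution is worse, at the level of exponents, than the simple random walk.

Matthes' exponent corresponds to the classical bound $\alpha_d\leq d-2+2/(d+1)$ \cite{hlawka}. The later bounds of Huxley \cite{huxley} and Guo \cite{guo} now transfer to all distributions with four moments. In dimensions $2,3,4$, the exponents $2/3$, $3/4$, $4/5$ may be replaced by any numbers below $285/416$, $243/316$, $43/52$, respectively. We do not determine the value of $\alpha_d$.

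\subsection{Discussion of methods and outline of the paper}

The first step is to find a lattice inside an arbitrary sum. We show that the frequencies at which the characteristic function of $W$ is not negligible all lie close to the dual of one lattice $\Gamma$ of mesh $\sqrt L$. Hence $W$ may be convolved with a wide kernel carried by $\Gamma$ at almost no cost. Replacing this kernel by its continuous counterpart costs a lattice point discrepancy. What remains is a smooth test function, for which the remainder has order $L$.

The study of level sets of characteristic functions goes back to Hal\'asz \cite{halasz} and Arak \cite{arak}, and underlies inverse Littlewood--Offord theory \cite{nv}. We use dissociated sets in the manner of Chang \cite{chang}. Different reductions to lattice problems appear in \cite{bg,gz} for quadratic forms and in \cite{gk} for anti-concentration.

The lattice $\Gamma$ changes with the summands, and the discrepancy that arises is shifted and weighted. Definition (\ref{alpha}) offers no such uniformity. The second step supplies it by combining three standard tools: Baire's theorem, a Littlewood--Paley decomposition and parabolic rescaling. This step also removes the Gaussian weight in the proof of optimality.

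Section \ref{s21} contains the results for convex bodies, and Section \ref{s22} the general results behind them. Two examples are given in Section \ref{s3}. The theorems of Section \ref{s22} are proved in Section \ref{s4}, and those of Section \ref{s21} are deduced in Section \ref{s5}.

\vspace{2mm}
\noindent\emph{Notation.} We write $e(u)=\exp(2\pi\mathrm{i}u)$ and $\widehat F(t)=\int F(x)e(-t\cdot x)\,dx$. For real $u$, $\langle u\rangle$ is the distance to the nearest integer and $\psi(u)=u-\lfloor u\rfloor-1/2$. The volume of $A$ is $|A|$, and $B(r)$ is the closed centred ball of radius $r$. The gauge of $K\in\cK_d$ is $\|\cdot\|_K$, and $\cK_d$ carries the topology of $C^\infty$ convergence of gauges on the unit sphere. A lattice $\Gamma$ has covolume $\det\Gamma$ and dual $\Gamma^*$. For bounded, compactly supported $G$, put
\[\cE_{R,z}(G)=\sum_{m\in\Z^d}G\Big(\frac{m+z}{R}\Big)-R^d\int G,\qquad \cE_R=\cE_{R,0}.\]
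Finally, $S_n$ is $n^{-1/2}$ times a sum of $n$ independent vectors uniform on $\{-1,1\}^d$. For even $n$ it lies in $\Gamma_n=2n^{-1/2}\Z^d$. The constants $c,C>0$ may change between occurrences, and never depend on the summands.

\section{Main results}

\subsection{Bounds for smooth convex bodies}\label{s21}

Let $W$, $L<\infty$ and $\Psi$ be as in the introduction. The lattice points of $B(R)$ lie on at most $R^2+1$ spheres, so $\alpha_d\geq d-2$. Together with the classical upper bound, this gives $d/(d+1)\leq\gamma_d\leq1$.

\begin{theorem}\label{main}
Let $\cC\subset\cK_d$ be compact and let $1/2\leq\gamma<\gamma_d$. There is a constant $C=C(\cC,\gamma)$ such that, for all $K\in\cC$, $a\in\R^d$ and $r>0$,
\begin{equation}\label{b1}
|\PP(W\in a+rK)-\Psi(a+rK)|\leq C(1+r)^CL^\gamma .
\end{equation}
If in addition $K=-K$, then
\begin{equation}\label{b2}
\sup_{r>0}|\PP(\|W\|_K\leq r)-\PP(\|Z\|_K\leq r)|\leq CL^\gamma .
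\end{equation}
\end{theorem}

\begin{theorem}\label{opt}
Suppose that, for every symmetric $K\in\cK_d$,
\[\sup_{r>0}|\PP(\|S_n\|_K\leq r)-\PP(\|Z\|_K\leq r)|=O_K(n^{-\gamma}).\]
Then $\gamma\leq\gamma_d$.
\end{theorem}

Huxley \cite{huxley} proved that $\alpha_2\leq131/208$. Guo \cite{guo} proved that $\alpha_d\leq d-2+\beta_d$ for $d\geq3$, where $\beta_3=73/158$ and
\[\beta_d=\frac{d^2+3d+8}{d^3+d^2+5d+4},\qquad d\geq4.\]
We use these results only for one fixed body at a time, as in (\ref{alpha}). Since $\beta_d<2/(d+1)$, we obtain the following.

\begin{corollary}\label{cor}
The bounds (\ref{b1}) and (\ref{b2}) hold for $1/2\leq\gamma<285/416$ if $d=2$, and for $1/2\leq\gamma<1-\beta_d/2$ if $d\geq3$. In every dimension this range includes exponents larger than $d/(d+1)$.
\end{corollary}

\begin{remark}
Some growth in $r$ is necessary in (\ref{b1}), because translates of large bodies approximate half-spaces. A general invertible covariance matrix $\Sigma$ is handled by passing to $\Sigma^{-1/2}W$ and $\Sigma^{-1/2}K$. Owing to the use of Baire's theorem, the constants in Theorem \ref{main} are not effective.
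\end{remark}

\begin{remark}
Hardy's lower bound for the circle \cite{hardy} gives $\gamma_2\leq3/4$. Smaller exponents than Huxley's have been announced for the disc \cite{ly,cgzz}. By Theorem \ref{unif} below, any such bound would improve Corollary \ref{cor} once it is known for all symmetric bodies in $\cK_2$.
\end{remark}

\subsection{Arbitrary sets and uniform lattice point bounds}\label{s22}

For a bounded Borel set $A$, a lattice $\Gamma$ and $z,\theta\in\R^d$, let
\[\cD(A;\Gamma,z,\theta)=\Big|\det\Gamma\sum_{y\in A\cap(\Gamma+z)}e(\theta\cdot y)-\int_Ae(\theta\cdot y)\,dy\Big|.\]
Let $\mathcal V$ be the compact set of $d\times d$ matrices $V$ with columns of length at most $16$ and $|\det V|\geq d^{-d/2}$. Put $h=\sqrt L$ and $\ell=\log(1/h)$, and define
\[\cD_h(A)=\sup\big\{\cD(A;hV\Z^d,z,\theta):\ V\in\mathcal V,\ z\in\R^d,\ |\theta|\leq\ell^2\big\}.\]
The next two theorems require neither convexity nor smoothness.

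\begin{theorem}\label{transfer}
Let $M\geq1$. There are $h_0,C>0$, depending only on $d$ and $M$, with the following property. If $h\leq h_0$ and $A^-,A,A^+$ are bounded Borel sets with $A^-+B(h^M)\subset A$ and $A+B(h^M)\subset A^+$, then
\[|\PP(W\in A)-\Psi(A)|\leq C\Big(\ell^{2d}\max_\pm\cD_h(A^\pm)+L|A^+|+|A^+\setminus A^-|\Big).\]
\end{theorem}

\begin{theorem}\label{converse}
Let $n$ be even and let $A\subset B(r)$ be a Borel set. For $z\in\R^d$ and $|\theta|\leq1$,
\[\cD(A;\Gamma_n,z,\theta)\leq C_d(r+\log n)^d\Big(\sup_{a\in\R^d}|\PP(S_n\in A-a)-\Phi(A-a)|+\frac1n\Big).\]
\end{theorem}

\begin{remark}
Given $\Gamma=hV\Z^d$ and $|\theta|\leq\ell^2$, choose an even $m$ of order $(h\ell^2)^{-2}$ such that $U=2m^{-1/2}(hV)^{-1}$ satisfies $|U^{-\intercal}\theta|\leq1$. Then
\[\cD(A;\Gamma,z,\theta)=|\det U|^{-1}\cD(UA;\Gamma_m,Uz,U^{-\intercal}\theta).\]
Thus, for sets of bounded diameter, the remainder for any $W$ is controlled by the error for $S_m$ on affine images of $A^\pm$, up to powers of $\ell$ and the terms $L$ and $|A^+\setminus A^-|$.
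\end{remark}

The last theorem concerns lattice points alone. Uniformity of this kind is usually obtained by re-examining the proof of a particular bound; see the discussion in \cite[Section 2]{bl}.

\begin{theorem}\label{unif}
Let $\alpha\geq d-2$, and let $\omega$ be a smooth, positive, even function on $\R^d$. Suppose that $\cE_R(\omega\one_K)=O_K(R^\alpha)$ for every symmetric $K\in\cK_d$. Then there is an integer $N$ such that, for every compact $\cC\subset\cK_d$,
\begin{equation}\label{ub}
|\cE_{R,z}(w\one_K)|\leq C\|w\|_{C^N}R^\alpha\log R
\end{equation}
for all $K\in\cC$, $z\in\R^d$, $R\geq2$ and smooth $w$. The constant $C$ depends only on $\cC$, $\alpha$ and $\omega$.
\end{theorem}

\section{Examples}\label{s3}

In both examples, $X_1,\ldots,X_n$ are i.i.d.\ and centred with identity covariance, and $1/2\leq\gamma<\gamma_d$.

\begin{example}[A non-Euclidean norm of a weighted sum]
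Let $\E|X_1|^4<\infty$ and $\sum_ia_i^2=1$. The norm $\|x\|=|x|+(\sum_jx_j^4)^{1/4}$ is smooth away from the origin, and its Hessian is positive in every non-radial direction. Its unit ball therefore lies in $\cK_d$, and (\ref{b2}) gives
\[\sup_{r>0}\Big|\PP\Big(\Big\|\sum_ia_iX_i\Big\|\leq r\Big)-\PP(\|Z\|\leq r)\Big|\leq C\Big(\E|X_1|^4\sum_ia_i^4\Big)^\gamma .\]
No arithmetic condition is placed on the weights or on the law of $X_1$.
\end{example}

\begin{example}[Likelihood ratio statistics]
Suppose that $X_1$ has a finite moment generating function near the origin, and let $I(x)=\sup_\theta(\theta\cdot x-\log\E\exp(\theta\cdot X_1))$. Then $T_n=2nI(\overline X)$ is the likelihood ratio statistic for $\theta=0$ in the exponential family generated by $X_1$. Its expansion under a Cram\'er-type condition, and the parity argument used below, are classical \cite{cg}.

The function $I$ is convex, and is smooth near $0$ with $I(x)=|x|^2/2+O(|x|^3)$. Put $K_0=B(1)$ and $K_\eta=\{y:2I(\eta y)\leq\eta^2\}$ for $\eta\neq0$. By the implicit function theorem, these sets form a smooth compact family in $\cK_d$ for $|\eta|\leq\eta_0$. With $W=\sqrt n\,\overline X$, we have $\{T_n\leq r^2\}=\{W\in rK_{r/\sqrt n}\}$.

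Since $K_{-\eta}=-K_\eta$, the smooth function $\eta\mapsto\Phi(rK_\eta)$ is even. Likewise, $\eta\mapsto(\Psi-\Phi)(rK_\eta)$ is odd, and it carries a factor $n^{-1/2}$. Taylor's theorem gives, for $r\leq\log n$ and large $n$,
\[\Psi(rK_{r/\sqrt n})=\PP(\chi_d^2\leq r^2)+O((\log n)^C/n).\]
Apply (\ref{b1}) with an exponent slightly above $\gamma$ for $r\leq\log n$, and use monotonicity for larger $r$. This yields
\[\sup_{x>0}|\PP(T_n\leq x)-\PP(\chi_d^2\leq x)|=O(n^{-\gamma}),\]
whether the family is lattice, singular or continuous.
\end{example}

\section{Almost periods and lattice point discrepancy}\label{s4}

\subsection{Proofs of Theorems \ref{transfer} and \ref{converse}}

Write $\varphi(t)=\E e(t\cdot W)$ and $\varphi_\Psi(t)=\int e(t\cdot x)\,\Psi(dx)$. The following lemma produces the lattice.

\begin{lemma}\label{period}
Let $Q\geq1$ and $h\leq1/3$, and put $\Lambda=\{t:|t|\leq h^{-Q},\ |\varphi(t)|\geq h^Q\}$. There is $V\in\mathcal V$ such that every point of $\Lambda$ lies within distance $C\ell^{3/2}$ of $(hV\Z^d)^*$, where $C=C(d,Q)$.
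\end{lemma}

\begin{proof}
Let $\xi_i'$ be an independent copy of $\xi_i$, and let $\mu$ be the sum over $i$ of the laws of $\xi_i-\xi_i'$. Then $\int xx^\intercal d\mu$ is twice the identity matrix, and $\int|x|^4d\mu\leq16h^2$. Since $1-\cos2\pi u\geq8\langle u\rangle^2$, we have $|\varphi(t)|^2\leq\exp(-8\int\langle t\cdot x\rangle^2d\mu)$. Hence
\begin{equation}\label{level}
\int\langle t\cdot x\rangle^2\,d\mu(x)\leq Q\ell/4,\qquad t\in\Lambda .
\end{equation}

Call $t_1,\ldots,t_k\in\Lambda$ dissociated if $|\sum_j\epsilon_jt_j|>1$ for every non-zero $\epsilon\in\{-1,0,1\}^k$. The $2^k$ subset sums are then $1$-separated and lie in $B(kh^{-Q})$. Thus $2^k\leq(1+2kh^{-Q})^d$, and so $k\leq C\ell$. Take a dissociated family with $k$ maximal. Every $t\in\Lambda$ is within distance $1$ of some $\sum_j\epsilon_jt_j$, so
\begin{equation}\label{span}
\langle t\cdot x\rangle\leq|x|+H(x),\qquad H(x):=\sum_{j=1}^k\langle t_j\cdot x\rangle .
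\end{equation}
By (\ref{level}) and the Cauchy--Schwarz inequality, $\int H^2d\mu\leq k^2Q\ell/4\leq C_1\ell^3$. Define
\[G=\{x:\ 0<|x|\leq8h,\ H(x)^2\leq4C_1\ell^3|x|^2\}.\]
Then $\int_{G^c}|x|^2d\mu\leq1/4+1/4$. For each unit vector $u$ we therefore have $\int_G(u\cdot x)^2d\mu\geq3/2$, whereas $\int_G|x|^2d\mu\leq2d$. It follows that some $x\in G$ has $|u\cdot x|\geq|x|/\sqrt{2d}$.

We may thus choose $x_1,\ldots,x_d\in G$ successively, with $x_j$ at distance at least $|x_j|/\sqrt{2d}$ from the span of its predecessors. Put $v_j=\lceil8h/|x_j|\rceil x_j$, so that $8h\leq|v_j|\leq16h$. The matrix $V$ with columns $v_j/h$ belongs to $\mathcal V$. For $t\in\Lambda$, (\ref{span}) and subadditivity of $\langle\cdot\rangle$ give
\[\langle t\cdot v_j\rangle\leq(1+2C_1^{1/2}\ell^{3/2})|v_j|\leq Ch\ell^{3/2}.\]
So $hV^\intercal t$ is within $Ch\ell^{3/2}$ of $\Z^d$. Since $V^{-1}$ is bounded on $\mathcal V$, the lemma follows.
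\end{proof}

The next estimate is standard, and we include its short proof.

\begin{lemma}\label{low}
If $\tau=2\pi t$ satisfies $L|\tau|^4\leq1$, then
\[|\varphi(t)-\varphi_\Psi(t)|\leq CL(|\tau|^4+|\tau|^6)\exp(-|\tau|^2/2).\]
\end{lemma}

\begin{proof}
Let $c_i=\E(\tau\cdot\xi_i)^4$, so that $\sum_ic_i\leq L|\tau|^4\leq1$. The number $z_i=\E e(t\cdot\xi_i)-1$ satisfies $|z_i|\leq c_i^{1/2}/2\leq1/2$. Therefore
\[\log(1+z_i)=-\tfrac12\E(\tau\cdot\xi_i)^2-\tfrac{\mathrm i}6\E(\tau\cdot\xi_i)^3+O(c_i).\]
Summing, $\varphi(t)=\exp(-|\tau|^2/2+b+O(L|\tau|^4))$, where $b=-\frac{\mathrm i}6\sum_i\E(\tau\cdot\xi_i)^3$. The number $b$ is purely imaginary, and $|b|\leq\sqrt{dL}\,|\tau|^3$ because $\sum_i\E|\xi_i|^3\leq\sqrt{dL}$. It remains to use $\exp(b)=1+b+O(|b|^2)$ and $\varphi_\Psi(t)=(1+b)\exp(-|\tau|^2/2)$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{transfer}.} Fix a smooth probability density $\rho$ supported in $B(1)$. Put $\eta=h^M$, $\rho_\eta=\eta^{-d}\rho(\cdot/\eta)$ and $F^\pm=\one_{A^\pm}*\rho_\eta$. Then $F^-\leq\one_A\leq F^+$ and $\int(F^+-F^-)=|A^+\setminus A^-|$. As $\Psi$ has a bounded density, it suffices to estimate $\E F(W)-\int F\,d\Psi$ for $F=F^\pm$.

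We have $|\widehat F(t)|\leq|A^+||\widehat\rho(\eta t)|$. With $Q=M(d+1)+2$, it follows that
\begin{equation}\label{tails}
h^Q\int|\widehat F|+\int_{|t|>h^{-Q}}|\widehat F|\leq C|A^+|\big(h^Q\eta^{-d}+h^Q\eta^{-d-1}\big)\leq CL|A^+|.
\end{equation}
Let $\Lambda$ and $\Gamma=hV\Z^d$ be given by Lemma \ref{period}. Fix a smooth even $\chi:\R^d\to[0,1]$ that equals $1$ on $B(1/2)$ and is supported in $B(1)$. Define a Schwartz function $\kappa$ and a finite signed measure $\lambda$ by
\[\widehat\kappa(t)=\chi(t/\ell^2),\qquad\lambda=\det\Gamma\sum_{y\in\Gamma}\kappa(y)\delta_y .\]
By Poisson summation, $\widehat\lambda(t)=\sum_{\nu\in\Gamma^*}\chi((t-\nu)/\ell^2)$. Non-zero vectors of $\Gamma^*$ have length at least $c/h$, so for small $h$ these terms have disjoint supports. Thus $0\leq\widehat\lambda\leq1$, and $\widehat\lambda=1$ on $\Lambda$ by Lemma \ref{period}. Fourier inversion and (\ref{tails}) give
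\begin{equation}\label{e1}
|\E F(W)-\E(F*\lambda)(W)|\leq\int_{\Lambda^c}|\widehat F||\varphi|\leq CL|A^+|.
\end{equation}

Next, for every $x$,
\[\one_{A^\pm}*(\lambda-\kappa)(x)=\det\Gamma\sum_{y\in A^\pm\cap(\Gamma+x)}\kappa(x-y)-\int_{A^\pm}\kappa(x-y)\,dy .\]
Inserting $\kappa(x-y)=\int\chi(\theta/\ell^2)e(\theta\cdot(x-y))\,d\theta$, and then convolving with $\rho_\eta$, we obtain
\begin{equation}\label{e2}
\|F*\lambda-F*\kappa\|_\infty\leq C\ell^{2d}\cD_h(A^\pm).
\end{equation}

Finally, Lemma \ref{low} applies on $B(\ell^2)$ when $h$ is small, so
\begin{equation}\label{e3}
\Big|\E(F*\kappa)(W)-\int F\,d\Psi\Big|\leq|A^+|\Big(\int_{|t|\leq\ell^2}|\varphi-\varphi_\Psi|+\int_{|t|>\ell^2/2}|\varphi_\Psi|\Big)\leq CL|A^+|.
\end{equation}
Adding (\ref{e1})--(\ref{e3}) completes the proof.\qed

\vspace{2mm}
\noindent\emph{Proof of Theorem \ref{converse}.} We may assume that $n$ is large. After translating $A$ by a bounded vector and increasing $r$ accordingly, we may take $z=0$. Since $S_n\in\Gamma_n$,
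\[\sum_{a\in\Gamma_n}e(\theta\cdot a)\PP(S_n\in A-a)=\E e(-\theta\cdot S_n)\sum_{y\in A\cap\Gamma_n}e(\theta\cdot y),\]
and $\E e(-\theta\cdot S_n)=\exp(-2\pi^2|\theta|^2)+O(1/n)$. On the other hand, Poisson summation gives
\[\det\Gamma_n\sum_{a\in\Gamma_n}e(\theta\cdot a)\Phi(A-a)=\exp(-2\pi^2|\theta|^2)\int_Ae(\theta\cdot x)\,dx+O(|A|/n).\]
Any translate of $A$ contains at most $C(1+r)^d/\det\Gamma_n$ points of $\Gamma_n$. Subtracting the two identities therefore yields
\[\cD(A;\Gamma_n,0,\theta)\leq C\det\Gamma_n\sum_{a\in\Gamma_n}|\PP(S_n\in A-a)-\Phi(A-a)|+C(1+r)^d/n .\]
By the same counting bound and Hoeffding's inequality, the terms with $|a|>r+\log n$ contribute at most
\[C(1+r)^d\{\PP(|S_n|>\log n)+\PP(|Z|>\log n)\}\leq C(1+r)^d/n.\]
There are at most $C(r+\log n)^d/\det\Gamma_n$ other terms.\qed

\subsection{Proof of Theorem \ref{unif}}

Throughout this section we assume the hypothesis of Theorem \ref{unif}. We write points as $(y,s)\in\R^{d-1}\times\R$ and put $y_m=m/R$ for $m\in\Z^{d-1}$. For a ball $\cB$, the concentric ball with $t$ times its radius is $t\cB$.

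\begin{lemma}\label{euler}
Let $N\geq d$. Let $w$ be smooth and supported in a fixed bounded cylinder, and let $f$ be smooth on the base of the cylinder with $\|f\|_{C^N}\leq C$. Then, for $R\geq1$,
\[\cE_R(w\one_{\{s\leq f(y)\}})=-\sum_mw(y_m,f(y_m))\psi(Rf(y_m))+O(\|w\|_{C^N}R^{d-2}).\]
\end{lemma}

\begin{proof}
For compactly supported smooth $u$, Euler's formula reads
\[\sum_{k\leq b}u(k)=\int_{-\infty}^bu-u(b)\psi(b)+\int_{-\infty}^bu'\psi .\]
Integration by parts shows that the last term is $O(\|u'\|_\infty+\|u''\|_1)$. Apply this to $u=w(y_m,\cdot/R)$ and $b=Rf(y_m)$, and sum over the $O(R^{d-1})$ relevant $m$. The errors add up to $O(\|w\|_{C^2}R^{d-2})$. The integrals add up to $R\sum_mJ(y_m)$, where $J(y)=\int_{-\infty}^{f(y)}w(y,s)\,ds$. By Poisson summation, this equals $R^d\int J+O(\|w\|_{C^N}R^{d-N})$.
\end{proof}

We first obtain uniformity near a piece of the paraboloid $q(y)=6-|y|^2$.

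\begin{lemma}\label{baire}
There are an open ball $\cB$ in the unit ball of $\R^{d-1}$, an integer $N\geq d+1$ and $\delta,C>0$ such that, with
\[\Sigma_R(f)=\sum_{m:\,y_m\in\cB}\omega(y_m,f(y_m))\psi(Rf(y_m)),\]
we have $|\Sigma_R(q+g)-\Sigma_R(q)|\leq CR^\alpha$ for all $R\geq1$ and all $g\in C_c^\infty(\cB)$ with $\|g\|_{C^N}\leq\delta$.
\end{lemma}

\begin{proof}
Take a smooth, even, convex function $\zeta$ with $\zeta''(0)>0$ and $\zeta(s)=|s|$ for $|s|\geq1$. The body $\{|y|^2+\zeta(s)\leq6\}$ is symmetric and belongs to $\cK_d$. Over $|y|\leq2$, its boundary consists of the graphs of $\pm q$.

Let $\mathcal F$ be the Fr\'echet space of smooth functions on $\R^{d-1}$ supported in the closed unit ball. For $g\in\mathcal F$, form $K_g$ by replacing these two graphs by those of $(q+g)(y)$ and $-(q+g)(-y)$. If $c<1$ is small, then $K_g$ is a symmetric member of $\cK_d$ for all $g$ in the open set $\mathcal U=\{\|g\|_{C^2}<c\}$. By hypothesis, $\mathcal U$ is the union of the sets
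\[E_k=\{g\in\mathcal U:\ |\cE_R(\omega\one_{K_g})|\leq kR^\alpha\text{ for all }R\geq1\},\qquad k\geq1 .\]
Each $E_k$ is closed in $\mathcal U$. Indeed, if $g_j\in E_k$ and $g_j\to g$, the inequality passes to the limit for every $R$ such that $\partial K_g$ misses $R^{-1}\Z^d$. This excludes only countably many $R$, and $R\mapsto\cE_R(\omega\one_{K_g})$ is right-continuous.

By Baire's theorem, some $E_k$ has non-empty interior. Functions with compact support in the open unit ball are dense in $\mathcal F$, as one sees by dilation. So one such function $g_1$ is an interior point of $E_k$. Choose $N\geq d+1$ and $\delta$ such that $g_1+g\in E_k$ whenever $g\in\mathcal F$ and $\|g\|_{C^N}\leq\delta$. Let $\cB$ be an open ball in the unit ball that is disjoint from the support of $g_1$.

Let $\widetilde\omega\in C_c^\infty(\R^d)$ agree with $\omega$ on $\cB\times[4,7]$. For $g$ as in the statement, the symmetry of $\omega$, of the bodies and of $\Z^d$ gives
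\[\cE_R(\omega\one_{K_{g_1+g}})-\cE_R(\omega\one_{K_{g_1}})=2\cE_R(\widetilde\omega\one_{\{s\leq q+g\}})-2\cE_R(\widetilde\omega\one_{\{s\leq q\}}).\]
The left side is at most $2kR^\alpha$ in modulus. Now apply Lemma \ref{euler} and $\alpha\geq d-2$.
\end{proof}

Perturbations of the boundary by about one lattice spacing allow us to insert an arbitrary smooth weight.

\begin{lemma}\label{weight}
With $\cB$ and $N$ as in Lemma \ref{baire}, there are $\delta',R_0,C>0$ such that
\[\Big|\sum_mv(y_m)\psi(Rf(y_m))\Big|\leq C\|v\|_{C^N}R^\alpha\log R\]
for all $R\geq R_0$, all $v\in C_c^\infty(\frac12\cB)$ and all smooth $f$ with $\|f-q\|_{C^N(\cB)}\leq\delta'$.
\end{lemma}

\begin{proof}
Take real and imaginary parts, add and subtract a multiple of a fixed bump function, and normalise. We may then assume that $v\geq0$, that $v$ is supported in $\frac34\cB$, and that $\|v\|_{C^N}\leq1$. Put $b(y)=v(y)/\omega(y,f(y))$, so that $\|b\|_{C^N}\leq C_0$. Write $v_m=v(y_m)$, $b_m=b(y_m)$, $\omega_m=\omega(y_m,f(y_m))$ and $F_m=Rf(y_m)$. Define
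\[G(\sigma,u)=\sum_{m:\,b_m\neq0}\omega_m\big[\psi(F_m+u+\sigma b_m)-\psi(F_m+u)\big].\]
We claim that
\begin{equation}\label{G}
|G(\sigma,u)|\leq C(1+|\sigma|)R^\alpha,\qquad\sigma,u\in\R .
\end{equation}
By periodicity, we may take $u\in[0,1]$. Let $\chi\in C_c^\infty(\cB)$ equal $1$ on $\frac34\cB$, and set
\[g_{\sigma,u}=\chi\cdot(f-q+u/R)+\sigma b/R .\]
If $\delta'$ and $c$ are small, $R_0$ is large and $|\sigma|\leq cR$, then $\|g_{\sigma,u}\|_{C^N}\leq\delta$. Lemma \ref{baire} then gives $\Sigma_R(q+g_{\sigma,u})-\Sigma_R(q+g_{0,u})=O(R^\alpha)$. In this difference, the terms with $b_m=0$ cancel. At the remaining points, $q+g_{\sigma,u}=f+(u+\sigma b)/R$, and the value of $\omega$ is $\omega_m+O((1+|\sigma|)/R)$. The difference is therefore $G(\sigma,u)+O((1+|\sigma|)R^{d-2})$, which proves (\ref{G}) for $|\sigma|\leq cR$. For $|\sigma|>cR$, the trivial bound $O(R^{d-1})$ suffices.

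The Fourier coefficients of $\psi$ are $c_0=0$ and $c_k=-1/(2\pi\mathrm ik)$. Fix a smooth even $\beta:\R\to[0,1]$, supported in $1/2\leq|t|\leq2$, with $\sum_{j\geq0}\beta(2^{-j}t)=1$ for $|t|\geq1$. Put $\psi_j(x)=\sum_k\beta(2^{-j}k)c_ke(kx)$. Choose Schwartz functions $\theta_1,\theta_2$ with
\[\int\theta_1(\sigma)e(\sigma t)\,d\sigma=t\quad(|t|\leq2C_0),\qquad\int\theta_2(u)e(ut)\,du=\frac{\beta(t)}t .\]
Comparing Fourier coefficients of continuous functions, we have for every $x$
\[\int\theta_2(u)\psi(x+2^{-j}u)\,du=\sum_{k\neq0}\frac{\beta(2^{-j}k)}{2^{-j}k}\,c_ke(kx).\]
Replace $x$ by $F_m+x+2^{-j}\sigma b_m$ and integrate against $\theta_1(\sigma)$. The right side becomes $b_m\psi_j(F_m+x)$. Since $\int\theta_1=0$ and $\omega_mb_m=v_m$, it follows from (\ref{G}) that
\begin{equation}\label{dyadic}
\sum_mv_m\psi_j(F_m+x)=\iint\theta_1(\sigma)\theta_2(u)G(2^{-j}\sigma,x+2^{-j}u)\,du\,d\sigma=O(R^\alpha),
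\end{equation}
uniformly in $j\geq0$ and $x\in\R$.

Finally, fix a smooth probability density $\rho$ supported in $[0,1]$, and let $\psi^\pm(x)=\int\psi(x\mp u/R)\rho(u)\,du$. Since $\psi(x+y)\leq\psi(x)+y$ for $y\geq0$,
\[\psi^--1/R\leq\psi\leq\psi^++1/R .\]
The Fourier coefficients of $\psi^\pm$ are $O(R/k^2)$. Taking the least $J$ with $2^J\geq R^2$, we get
\[\psi^\pm(x)=\sum_{j=0}^J\int\psi_j(x\mp u/R)\rho(u)\,du+O(1/R).\]
By (\ref{dyadic}), $\sum_mv_m\psi^\pm(F_m)=O(R^\alpha\log R)$. As $v\geq0$ and $\sum_mv_m=O(R^{d-1})$, the same bound holds for $\psi$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{unif}.} Take $N$ from Lemma \ref{baire}. The bound is trivial for bounded $R$, so let $R$ be large. Fix $K_*\in\cC$ and $x_*\in\partial K_*$. It suffices to prove (\ref{ub}) for $K$ near $K_*$ and $w$ supported near $x_*$. Indeed, a partition of unity then leaves a weight $w$ that vanishes on a neighbourhood of $\partial K_*$. For such $w$ and $K$ near $K_*$, the function $w\one_K$ is smooth, and Poisson summation gives $\cE_{R,z}(w\one_K)=O(\|w\|_{C^N})$. Compactness of $\cC$ then completes the argument.

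Since the curvature is positive, there are affine coordinates in which $x_*=0$ and $K_*$ is locally the region below a smooth graph $s=-|y|^2+O(|y|^3)$. Under $(y,s)\mapsto(y/t,s/t^2)$ with $t\to0$, this graph converges to $s=-|y|^2$ in $C^{N+1}$ on every compact set. Let $y_*$ be the centre of $\cB$. The affine map
\[(y,s)\mapsto(y+y_*,\ s+q(y_*)-2y_*\cdot y)\]
takes the limit to the graph of $q$. Hence there is an affine bijection $\mathcal T$ such that $\mathcal Tx_*\in\frac14\cB\times(1,9)$ and, for $K=K_*$,
\begin{equation}\label{chart}
\mathcal TK\text{ agrees with }\{s\leq f(y)\}\text{ in }2\cB\times(0,10),\qquad\|f-q\|_{C^{N+1}(2\cB)}<\delta'/2 .
\end{equation}
The convergence also holds on larger cylinders, so by the implicit function theorem these properties survive small changes of $\mathcal T$ and $K$. We may therefore assume that the linear part $U$ of $\mathcal T$ has rational entries, and that (\ref{chart}) holds for all $K$ near $K_*$, with $f$ depending on $K$. Let $w$ be supported in $\mathcal T^{-1}(\frac14\cB\times(1,9))$.

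Choose a positive integer $D$ with $D\Z^d\subset U\Z^d$, and put $R'=R/D$. The set $\mathcal T((\Z^d+z)/R)$ is a disjoint union of $k=D^d/|\det U|$ translates of $\Z^d/R'$. Consequently, for some $z_1,\ldots,z_k\in[0,1)^d$,
\[\cE_{R,z}(w\one_K)=\sum_{i=1}^k\cE_{R'}(G_i),\qquad G_i=\big((w\one_K)\circ\mathcal T^{-1}\big)(\cdot+z_i/R').\]
The translations here are $O(1/R)$. By (\ref{chart}), for large $R$ we have $G_i=w_i\one_{\{s\leq f_i(y)\}}$, where $\|f_i-q\|_{C^N(\cB)}\leq\delta'$, the weight $w_i$ is supported in $\frac12\cB\times(0,10)$, and $\|w_i\|_{C^N}\leq C\|w\|_{C^N}$. Lemma \ref{euler}, followed by Lemma \ref{weight} with $v(y)=w_i(y,f_i(y))$, gives (\ref{ub}).\qed

\section{Proofs of Theorems \ref{main} and \ref{opt}}\label{s5}

\noindent\emph{Proof of Theorem \ref{main}.} The left side of (\ref{b1}) is at most $C(1+\sqrt L)$, and $\gamma\geq1/2$. We may therefore assume that $h$ is small. Choose $\alpha$ with $\alpha_d<\alpha<d-2\gamma$. Theorem \ref{unif} applies with $\omega\equiv1$ to the compact family $\{V^{-1}K:V\in\mathcal V,\ K\in\cC\}$.

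Choose $c>0$ with $B(c)\subset K$ for all $K\in\cC$. We use Theorem \ref{transfer} with $M=2$ and
\[A=a+rK,\qquad A^\pm=a+(r\pm L/c)K,\]
taking $A^-=\emptyset$ if $r\leq L/c$. The required inclusions follow from convexity, and
\[L|A^+|+|A^+\setminus A^-|\leq C(1+r)^dL.\]
Consider $A'=a+r'K$ with $0<r'\leq r+L/c$. Put $R=r'/h$ and $w(x)=e(r'\theta\cdot Vx)$. The substitution $y=a+r'Vx$ gives, for a suitable $z'$,
\[\cD(A';hV\Z^d,z,\theta)=h^d|\det V|\,\big|\cE_{R,z'}(w\one_{V^{-1}K})\big|.\]
For $R\leq2$ this is $O(h^d)$. For $R\geq2$ and $|\theta|\leq\ell^2$, by (\ref{ub}) it is at most $Ch^d(1+r'\ell^2)^NR^\alpha\log R$. Hence
\[\cD_h(A^\pm)\leq C(1+r)^C\ell^CL^{(d-\alpha)/2}.\]
Since $\gamma<(d-\alpha)/2\leq1$, Theorem \ref{transfer} yields (\ref{b1}).

Now let $K=-K$, so that $\Psi(rK)=\Phi(rK)$, and put $r_0=\log(1/L)$. For $r\leq r_0$, the bound in (\ref{b2}) follows from (\ref{b1}) with an exponent in $(\gamma,\gamma_d)$. For $r>r_0$, both $\PP(\|W\|_K>r)$ and $\PP(\|Z\|_K>r)$ are then at most $\PP(\|Z\|_K>r_0)+CL^\gamma$, which is $O(L^\gamma)$.\qed

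\vspace{2mm}
\noindent\emph{Proof of Theorem \ref{opt}.} For even $n$, the variable $|S_n|^2$ takes values in $(4/n)\Z$ and is at most $2d$ with probability at least $1/2$. It therefore has an atom of size at least $c/n$. Taking $K=B(1)$ shows that $\gamma\leq1$.

Let $K\in\cK_d$ be symmetric and let $R$ be large. Choose an even $n$ with $|n-4R^2|\leq1$, and put $r=2R/\sqrt n=1+O(R^{-2})$. Then $S_n\in rK$ if and only if $S_n=2m/\sqrt n$ for some $m\in RK\cap\Z^d$. By Stirling's formula, uniformly in such $m$,
\[\PP(S_n=2m/\sqrt n)=R^{-d}\big(p(m/R)+O(R^{-2})\big).\]
Also, $\Phi(rK)=\Phi(K)+O(R^{-2})$. Thus
\[\cE_R(p\one_K)=R^d\big(\PP(S_n\in rK)-\Phi(rK)\big)+O(R^{d-2})=O_K(R^{d-2\gamma}).\]
This is the hypothesis of Theorem \ref{unif} with $\omega=p$ and $\alpha=d-2\gamma\geq d-2$. Its conclusion, with $w\equiv1$ and $z=0$, gives
\[\#(RK\cap\Z^d)-R^d|K|=O_K(R^{d-2\gamma}\log R)\]
for every $K\in\cK_d$. Hence $\alpha_d\leq d-2\gamma$, that is, $\gamma\leq\gamma_d$.\qed

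\begin{thebibliography}{99}
\bibitem{arak} Arak, T. V. On the convergence rate in Kolmogorov's uniform limit theorem I. \emph{Theory Probab. Appl.} {\bf26} (1981), 219--239.
\bibitem{azu} Assylbekov, Zh. A., Zubov, V. N. and Ulyanov, V. V. On approximating some statistics of goodness-of-fit tests in the case of three-dimensional discrete data. \emph{Sib. Math. J.} {\bf52} (2011), 571--584.
\bibitem{bl} Baur, M. and Larson, S. Robin counting functions on cuboids in the critical scaling regime. arXiv:2609.02297, 2026.
\bibitem{bg} Bentkus, V. and G\"otze, F. Uniform rates of convergence in the CLT for quadratic forms in multidimensional spaces. \emph{Probab. Theory Related Fields} {\bf109} (1997), 367--416.
\bibitem{br} Bhattacharya, R. N. and Ranga Rao, R. \emph{Normal Approximation and Asymptotic Expansions.} Wiley, 1976.
\bibitem{cgzz} Cen, X., Gao, X., Zhang, C. and Zhang, J. A new bound for the Gauss circle problem. arXiv:2610.21730, 2026.
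\bibitem{cg} Chandra, T. K. and Ghosh, J. K. Valid asymptotic expansions for the likelihood ratio statistic and other perturbed chi-square variables. \emph{Sankhy\=a A} {\bf41} (1979), 22--47.
\bibitem{chang} Chang, M.-C. A polynomial bound in Freiman's theorem. \emph{Duke Math. J.} {\bf113} (2002), 399--419.
\bibitem{esseen} Esseen, C.-G. Fourier analysis of distribution functions. \emph{Acta Math.} {\bf77} (1945), 1--125.
\bibitem{gh} G\"otze, F. and Hipp, C. Asymptotic expansions in the central limit theorem under moment conditions. \emph{Z. Wahrsch. Verw. Gebiete} {\bf42} (1978), 67--87.
\bibitem{gz} G\"otze, F. and Zaitsev, A. Yu. Explicit rates of approximation in the CLT for quadratic forms. \emph{Ann. Probab.} {\bf42} (2014), 354--397.
\bibitem{gk} Grebennikov, A. and Kwan, M. Geometric Littlewood--Offord problems via lattice point counting. Preprint, 2025.
\bibitem{guo} Guo, J. On lattice points in large convex bodies. \emph{Acta Arith.} {\bf151} (2012), 83--108.
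\bibitem{halasz} Hal\'asz, G. Estimates for the concentration function of combinatorial number theory and probability. \emph{Period. Math. Hungar.} {\bf8} (1977), 197--211.
\bibitem{hardy} Hardy, G. H. On the expression of a number as the sum of two squares. \emph{Quart. J. Math.} {\bf46} (1915), 263--283.
\bibitem{hlawka} Hlawka, E. \"Uber Integrale auf konvexen K\"orpern I. \emph{Monatsh. Math.} {\bf54} (1950), 1--36.
\bibitem{huxley} Huxley, M. N. Exponential sums and lattice points III. \emph{Proc. London Math. Soc.} {\bf87} (2003), 591--609.
\bibitem{ly} Li, X. and Yang, X. An improvement on Gauss's circle problem and Dirichlet's divisor problem. arXiv:2308.14859, 2023.
\bibitem{matthes} Matthes, T. K. The multivariate central limit theorem for regular convex sets. \emph{Ann. Probab.} {\bf3} (1975), 503--515.
\bibitem{nv} Nguyen, H. and Vu, V. Optimal inverse Littlewood--Offord theorems. \emph{Adv. Math.} {\bf226} (2011), 5298--5319.
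\bibitem{uz} Ulyanov, V. V. and Zubov, V. N. Refinement on the convergence of one family of goodness-of-fit statistics to chi-squared distribution. \emph{Hiroshima Math. J.} {\bf39} (2009), 133--161.
\bibitem{yarnold} Yarnold, J. K. Asymptotic approximations for the probability that a sum of lattice random vectors lies in a convex set. \emph{Ann. Math. Statist.} {\bf43} (1972), 1566--1580.
\end{thebibliography}
\end{document}
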